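\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\mE}{\mathfrak E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\mi}{\mathrm i}
\newcommand{\me}{\mathrm e}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sine}{\mathsf{Sine}}
\setlist[enumerate]{label=\textnormal{(\roman*)},leftmargin=*}

\title{\large\bf THE DELOCALISED PHASE OF THE ULTRAMETRIC ENSEMBLE}
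\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the delocalised phase of the ultrametric random operator of
Fyodorov, Ossipov and Rodriguez, in which blocks of $2^r$ sites are coupled
by independent GOE matrices of variance $t_r$. For geometrically decaying
couplings with $2^rt_r$ bounded below, the spectrum is almost surely purely
absolutely continuous if $\sum_r(2^rt_r)^{-1}$ converges, and purely
singular continuous if it diverges. For $t_r=2^{-(1+\varepsilon)r}$ and every
$\varepsilon\in(-1,0)$, we also prove continuity and positivity of the
density of states, a local law, complete delocalisation of eigenvectors, and
GOE statistics at every fixed energy. This settles two problems of von
Soosten and Warzel, whose delocalisation results required $\varepsilon<-1/2$
and assumed a lower bound on the density of states. In proving this bound, we
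describe the environment of a site by a Laguerre--P\'olya function and
control it in the coordinates that Assiotis and Li use for infinite Dyson
Brownian motion.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Setting and motivation}
The ultrametric ensemble was proposed by Fyodorov, Ossipov and Rodriguez in
2009 as a model of the Anderson transition \cite{FOR} with Dyson's
hierarchical geometry \cite{Dyson}. It is assembled recursively. Two
independent copies of size $2^{n-1}$ are placed side by side and then evolved
together by matrix Brownian motion for a time $t_n$. For
$t_n=2^{-(1+\varepsilon)n}$, the prediction of \cite{FOR} is that eigenvectors
are localised when $\varepsilon>0$, critical when $\varepsilon=0$ and extended
when $\varepsilon<0$, however strong the diagonal disorder. Numerical evidence
is given in \cite{FOR,BS}. When $\varepsilon>-1$, a bounded number of entries
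carries most of the variance of each row, so the model has no mean-field
parameter.

We prove the prediction on the whole extended side and locate the boundary of
the absolutely continuous phase exactly. The boundary is decided by the
convergence of one series, and it depends neither on the energy nor on the
strength of the disorder.

The rigorous study of the model is due to von Soosten and Warzel. They proved
localisation and Poisson statistics for $\varepsilon>0$, and treated the
mean-field regime $\varepsilon<-1$, in \cite{vSW1}. For
$-1<\varepsilon<-1/2$ they obtained H\"older continuous spectral measures,
complete delocalisation and GOE statistics, on any interval where the
finite-volume densities of states stay bounded below \cite{vSW2}. That paper
leaves two problems open: the existence of such an interval, and the remaining
negative values of $\varepsilon$. Absolute continuity was not obtained there
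for any $\varepsilon$. For other disordered operators, absolutely continuous
spectrum is known on trees \cite{Klein,AW}, and a recent preprint treats the
weakly disordered Anderson model in dimensions at least three \cite{OAI}.
Localisation lengths of power-law band matrices, the Euclidean relatives of
the present model, are studied in \cite{FYY}.

One step is phrased in the notation of Assiotis and Li \cite{AL}. They encode a
configuration $(x_j)$ by a Laguerre--P\'olya entire function. Besides the
visible particles, they retain as separate coordinates the reciprocal sum
$\gamma_1$ and the reciprocal-square sum $\delta$, which record the effect of
particles escaping to infinity. We attach such a function to each site of the
ultrametric matrix. It determines the law of the self-energy of the site, and
the two coordinates become its mean and half its variance. Tightness of these
coordinates gives the lower bounds on the density of eigenvalues that were
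missing in \cite{vSW2}. We borrow the coordinates from \cite{AL}, but do not
need its limit theorems.

\subsection{Main results}
Theorem A concerns the operator in infinite volume and general couplings.
Theorem B concerns large finite matrices.

\smallskip\noindent\textbf{The model.}
We use the real symmetric model of \cite{vSW2}. Put $N_r=2^r$. The
\emph{blocks of level $r$} are the sets $\{jN_r+1,\dots,(j+1)N_r\}$, $j\ge0$.
The one containing $x$ is $B_r(x)$, and $B_r=B_r(1)$. Let $\Phi_r$ be the
direct sum, over the blocks of level $r$, of GOE matrices whose entries have
variance $(1+\ind_{x=y})/N_r$. All these matrices are independent. Given
positive couplings $(t_r)_{r\ge0}$, set
\[
 H=\sum_{r\ge0}\sqrt{t_r}\,\Phi_r\quad\text{on }\ell^2(\mathbb N),
 \qquad
 H_n=\sum_{r=0}^n\sqrt{t_r}\,\Phi_r\big|_{B_n}.
\]
The coupling $t_0$ is the strength of the diagonal disorder. We write $\mu_x$
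for the spectral measure at the site $x$, $\rho_n$ for the mean density of
states of $H_n$, and $S_n(z)=N_n^{-1}\tr(H_n-z)^{-1}$.

\smallskip\noindent\textbf{Conditions on the couplings.}
The time $t_r$, measured in units of the local relaxation time $1/N_r$, is
$\tau_r=N_rt_r$. Throughout the paper we assume
\begin{equation}\label{eq:R}
 0<\liminf_{r\to\infty}\frac{t_{r+1}}{t_r}
 \le\limsup_{r\to\infty}\frac{t_{r+1}}{t_r}<1,
 \qquad \inf_r\tau_r>0.
\end{equation}
This includes $t_r=2^{-(1+\varepsilon)r}$ for $-1<\varepsilon\le0$.

\begin{thmA}
Assume \eqref{eq:R}.
\begin{enumerate}
\item There are $c,C>0$ such that $c\,\me^{-Cu^2}\le\rho_n(u)\le C$ for all
$n$ and $u\in\R$.
\item If $\sum_r\tau_r^{-1}<\infty$, then almost surely the spectrum of $H$
is $\R$ and is purely absolutely continuous.
\item If $\sum_r\tau_r^{-1}=\infty$, then almost surely the spectrum of $H$
is purely singular continuous.
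\end{enumerate}
\end{thmA}
\begin{proof}
Part (i) is contained in Theorem~\ref{thm:lower}, and (ii) is
Proposition~\ref{prop:ac}. Propositions~\ref{prop:singular}
and~\ref{prop:noatoms} together give (iii).
\end{proof}

For example, $t_r=2^{-r}(r+1)^q$ gives absolutely continuous spectrum if $q>1$
and singular continuous spectrum if $0\le q\le1$. The criterion has a
probabilistic meaning. The random walk with jump rates $\E H_{xy}^2$ has a
generator with eigenvalues $-\sum_{j>r}t_j$, of spectral weight $2^{-r-1}$ at
each site. Hence $H$ has absolutely continuous spectrum exactly when this walk
is transient.

\smallskip\noindent\textbf{Polynomially growing times.}
For the second theorem we also assume that, for some $\sigma>0$ and all large
$r$,
\begin{equation}\label{eq:P}
 N_r^{-1+\sigma}\le t_r\le N_r^{-\sigma}.
\end{equation}
This includes every $\varepsilon\in(-1,0)$. An event has \emph{overwhelming
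probability} if its complement has probability $O(N^{-D})$ for every $D$,
where $N$ is the size of the matrix. We denote by $\Sine_1$ the bulk limit of
the GOE, normalised to have intensity one.

\begin{thmB}
Assume \eqref{eq:R} and \eqref{eq:P}. Then $\E\mu_1$ has a continuous and
strictly positive density $\rho$ on $\R$. Let $W$ be a compact interval,
$0<\alpha<\sigma$ and $N=2^n$.
\begin{enumerate}
\item For some $c>0$, with overwhelming probability,
\[
 \sup_{u\in W}\big|\im S_n(u+\mi N^{-1+\alpha})-\pi\rho(u)\big|\le N^{-c}.
\]
\item With overwhelming probability, every normalised eigenvector of $H_n$
with eigenvalue in $W$ satisfies $\|\psi\|_\infty\le N^{-1/2+\alpha}$.
\item For every $E\in\R$, the points $N\rho(E)(\lambda_j-E)$, where
$\lambda_j$ are the eigenvalues of $H_n$, converge in distribution to
$\Sine_1$ in the vague topology.
\end{enumerate}
\end{thmB}
\begin{proof}
Proposition~\ref{prop:locallaw} gives the density and (i).
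Parts (ii) and (iii) are Propositions~\ref{prop:vectors} and~\ref{prop:sine}.
\end{proof}

\smallskip\noindent\textbf{Extensions of previous results.}
By Theorem A(i), every compact interval is a bulk set in the sense of
\cite[Definition~1.1]{vSW2}. Theorem B extends the finite-volume results of
that paper from $(-1,-1/2)$ to $(-1,0)$, without any hypothesis on the density
of states. Theorem A(ii) gives absolute continuity, which is new even for
$\varepsilon<-1/2$. Theorem A(iii) shows that its hypothesis is necessary, and
identifies the spectral type at the critical point $\varepsilon=0$.

\subsection{Strategy of proof}
Averaging over one diagonal entry expresses the density of states at $u$ as
$\E\,p(u+\Sigma)$, where $p$ is a Gaussian density and $\Sigma$ is the
self-energy of the site. Given the rest of the matrix, the characteristic
function of $\Sigma$ is $\mE(2\mi\,\cdot)^{-1/2}$ for a real-rooted
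polynomial $\mE$. Wegner's estimate bounds the intensity of its zeros, and
hence $\delta$. It does not bound $\gamma_1$, which is sensitive to the
distant zeros. We recover $\gamma_1$ by summing over the levels of the
hierarchy. These bounds survive conditioning on everything outside a small
block. They therefore still hold on the rare event that an interval contains
few eigenvalues, and this yields a recursion for the probability of that
event.

For the spectral type, we follow the imaginary part $h$ of a diagonal
resolvent entry along a horizontal line whose height $\eta$ decreases at
constant speed $\kappa$. For convex $\Theta$, the drift of
$\int\Theta(h)\,\dd u$ has two main terms. The first has the sign of
$\kappa-\im S$, where $S$ is the normalised trace of the resolvent. The second
comes from the noise and has relative size $1/\tau_r$ at level $r$. If the
line descends slowly, the lower bounds make the first term dissipative, and
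$h$ stays uniformly integrable when $\sum\tau_r^{-1}<\infty$. If it descends
quickly, both terms act in the same direction, and divergence of the series
drives $h$ to zero.

For Theorem B we use the characteristics of the stochastic Burgers equation
for $S$. The two-sided density bounds force the hyperbolic derivative of $S$
to contract at each level. Then $S_n$ is close to an average of many
independent terms, which gives the local law. The sine limit follows from the
theorem of Landon, Sosoe and Yau \cite{LSY}.

\subsection{Future directions}
Theorem B needs polynomial growth of $\tau_r$. We expect, but do not prove,
that the sine limit holds whenever $\tau_r\to\infty$. By Theorem A(iii), GOE
statistics would then coexist with singular spectrum when $\tau_r=r+1$. We
also do not treat couplings with $\inf_r\tau_r=0$, or non-Gaussian entries.

\subsection{Organisation of the paper}
Section~\ref{sec:prelim} sets up the flow and recalls spectral averaging.
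Section~\ref{sec:LP} introduces the entire function of a site and proves the
lower bounds. Section~\ref{sec:type} determines the spectral type.
Section~\ref{sec:finite} proves Theorem B and does not depend on
Section~\ref{sec:type}.

\section{Preliminaries}\label{sec:prelim}
Constants $c,C>0$ may change from line to line. They may depend on $(t_r)$ and
on parameters that have been fixed, but not on the level or the time. A
superscript $(A)$ indicates that the rows and columns in $A$ have been
deleted. We write $\cN(I)$ for the number of eigenvalues in an interval $I$.
By interlacing, deleting one site changes $\cN(I)$ by at most one.

\subsection{The operator and the flow}
The first lemma allows us to pass from finite to infinite volume. For
power-law couplings see also \cite{vSW2}.
\begin{lemma}\label{lem:sa}
Almost surely, $H$ is essentially self-adjoint on finitely supported vectors,
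and $H_n\oplus0\to H$ in the strong resolvent sense.
\end{lemma}
\begin{proof}
The norms $\|\Phi_r|_{B_r}\|$ have bounded expectations. Thus
$\epsilon_n=\sum_{r>n}\sqrt{t_r}\|\Phi_r|_{B_r}\|\to0$ almost surely. If $P$
is the projection onto $\ell^2(B_n)$, then $\|(H-H_n)P\|\le\epsilon_n$.
Suppose $H^*\psi=\pm\mi\psi$. Since $\langle H_nP\psi,\psi\rangle$ is real,
$\|P\psi\|^2=|\im\langle HP\psi,\psi\rangle|\le\epsilon_n\|\psi\|^2$. Hence
$\psi=0$. Convergence on a core implies strong resolvent convergence.
\end{proof}

Put $T_n=t_1+\dots+t_n$ and $T=\lim T_n$. We call $[T_{n-1},T_n)$
\emph{stage $n$}. During this stage we set $N=N_n$ and
\[
 H(s)=H_{n-1}\oplus H_{n-1}'+X_n(s-T_{n-1}).
\]
Here $H_{n-1}'$ is the copy of $H_{n-1}$ on $B_n\setminus B_{n-1}$, and $X_n$
is a symmetric matrix Brownian motion with
$X_n(t_n)=\sqrt{t_n}\,\Phi_n|_{B_n}$. Thus $H(T_n-)=H_n$. By \eqref{eq:R},
\begin{equation}\label{eq:remaining}
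 ct_n\le T-s\le Ct_n\qquad\text{in stage }n.
\end{equation}

A \emph{model matrix} is any of the matrices $H(s)$ or $H_n$. It is an
ultrametric matrix whose last coupling may have been reduced. Its entries are
independent up to symmetry. Its diagonal entries have a centred Gaussian
density $p$ with variance in $[2t_0,C]$. Its law, like that of $H$, is
invariant under the permutations that map blocks to blocks, and these act
transitively on sites. We refer to this as \emph{site symmetry}.

For a model matrix with resolvent $G$ and $z=u+\mi\eta$, $\eta>0$, write
\[
 S(z)=N^{-1}\tr G(z)=a+\mi b,\qquad h=\im G_{11}(z).
\]
The process $h$ is continuous in $s$. At the time $T_n$, the function $S$ is
replaced by its average with an independent copy. The spectral theorem gives,
for $k\ge1$,
\begin{equation}\label{eq:derivatives}
 |\partial_z^kG_{11}|\le k!\,h/\eta^k,\qquad
 |\partial_z^kS|\le k!\,b/\eta^k,\qquad |S|^2\le b/\eta.
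\end{equation}
Within a stage, It\^o's formula gives (see \cite[Theorem~4.1]{vSW1})
\begin{equation}\label{eq:flow}
 \dd G=\Big(S\,\partial_zG+\frac1{2N}\partial_z^2G\Big)\dd s-G\,\dd X_n\,G.
\end{equation}
The martingale part $M$ of $G_{11}$ has
$\dd\langle M,\overline M\rangle=2h^2(N\eta^2)^{-1}\dd s$ and
$\dd\langle M,M\rangle=2N^{-1}(\partial_zG_{11})^2\dd s$. With subscripts
$u,\eta$ denoting partial derivatives, $\partial_zG_{11}=h_\eta+\mi h_u$.
The martingale part of $S$ has Hermitian bracket
$2N^{-3}\tr|G|^4\,\dd s$. Therefore
\begin{equation}\label{eq:brackets}
 \dd\langle h\rangle=\frac1N\Big(\frac{h^2}{\eta^2}-h_\eta^2+h_u^2\Big)\dd s,
 \qquad
 \dd\langle S,\overline S\rangle\le\frac{2b}{N^2\eta^3}\,\dd s.
\end{equation}

\subsection{Spectral averaging}
All our upper bounds on eigenvalue counts come from the diagonal entries.
\begin{lemma}\label{lem:wegner}
Let $A$ be a deterministic real symmetric matrix. Let $V$ be diagonal, with
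independent entries whose densities are bounded by $w_y$, and put
$w=\sum_yw_y$. The following bounds hold for $A+V$.
\begin{enumerate}
\item $\E\mu_y(I)\le w_y|I|$ for Borel sets $I$, even when only $V_y$ is
averaged. In particular, $\E\cN(I)\le w|I|$.
\item $\E\,\me^{\cN(I)}\le\me^{2w|I|}$ for intervals $I$.
\item $\E[\im G_{xx}\im G_{yy}-(\im G_{xy})^2]\le\pi^2w_xw_y$ for $x\ne y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is spectral averaging \cite{Wegner,AW}; its first assertion also
holds for self-adjoint operators in infinite dimension. Part (iii) is Minami's
inequality \cite{Minami,GV}. For (ii) we follow \cite{CGK}. Interlacing gives
\[
 k\binom{\cN(I)}k\le\sum_y\mu_y(I)\binom{\cN^{(y)}(I)}{k-1}.
\]
By (i) and induction, $\E\binom{\cN(I)}k\le(w|I|)^k/k!$. Multiply by
$(\me-1)^k$ and sum.
\end{proof}

For a model matrix, $N\eta b=\int_0^1\cN(I_y)\,\dd y$, where $I_y$ is the
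interval on which $\eta^2/|\lambda-z|^2>y$. We have
$\int_0^1|I_y|\,\dd y=\pi\eta$. H\"older's inequality and (ii) give
$\E\,\me^{N\eta b}\le\me^{C_0N\eta}$ for a constant $C_0\ge1$. Hence, as in
\cite[Theorem~2.2]{vSW2},
\begin{equation}\label{eq:upper}
 \PP(b>C_0+y)\le\me^{-yN\eta},\qquad y>0.
\end{equation}
The mean density of states has bounded second moment. For $\eta\le2$ it
follows that $\int(1+|u|)^{1/2}\,\E b\,\dd u\le C$. Since $\E h=\E b$,
the inequalities of Jensen and H\"older give
\begin{equation}\label{eq:threequarters}
 \E\int h^{3/4}\,\dd u\le\int(\E b)^{3/4}\,\dd u\le C,\qquad \eta\le2.
\end{equation}

\section{Entire functions and lower bounds for the density}\label{sec:LP}
\subsection{The main bound}
The following theorem is the input for both absolute continuity and the local
law. It holds at all energies and on almost microscopic scales.
\begin{theorem}\label{thm:lower}
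The following hold uniformly over model matrices of size $N=2^n$.
\begin{enumerate}
\item The mean density of states lies between $c\,\me^{-Cu^2}$ and $C$.
\item For each compact interval $W$ there are $c,C>0$ such that, for all
$n\ge1$ and all intervals $I\subset W$,
\[
 \PP\big(\cN(I)\le cN|I|\big)\le C\exp\big(-cN|I|/n^C\big).
\]
\end{enumerate}
\end{theorem}

In this section $H$ denotes the model matrix and $t_r$ its own couplings.
Apart from $t_0$, only upper bounds on the couplings are used.

\subsection{The entire function of a site}
Fix a site $x$ and $u\in\R$. Almost surely $u$ is not an eigenvalue of any
principal submatrix. Let $v$ be column $x$ of $H$ without its diagonal entry,
and put
\[
 R=(H^{(x)}-u)^{-1},\qquad \Sigma(u)=\langle v,Rv\rangle.
\]
Schur's formula is $G_{xx}(z)=(H_{xx}-z-\Sigma(z))^{-1}$. Thus $\mu_x$ has an
atom of mass $(1+\Sigma'(u))^{-1}$ at each solution of $H_{xx}=u+\Sigma(u)$.
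A change of variables gives
\begin{equation}\label{eq:averaging}
 \E\big[\mu_x(I)\mid H^{(x)},v\big]=\int_Ip\big(u+\Sigma(u)\big)\,\dd u.
\end{equation}

For $m\le n$, split $v=v_\le+v_>$ into the contributions of the levels
$r\le m$ and $r>m$. These Gaussian vectors are independent of each other and
of $H^{(x)}$. If $P_r$ is the coordinate projection onto
$B_r(x)\setminus\{x\}$, the covariance of $v_\le$ is the diagonal matrix
\[
 D=\sum_{r=1}^m\frac{t_r}{N_r}P_r,\qquad \tr D\le T.
\]

\begin{definition}
Let $A=D^{1/2}RD^{1/2}$, restricted to the range of $D$, and let $\alpha_j$ be
its eigenvalues. The entire function of the site and its parameters are
\[
 \mE(z)=\det(1-zA)=\me^{-\gamma_1z}\prod_j(1-\alpha_jz)\,\me^{\alpha_jz},
 \qquad \gamma_1=\sum_j\alpha_j,\qquad \delta=\sum_j\alpha_j^2.
\]
\end{definition}

These are the coordinates of \cite{AL}, without a cutoff at the origin. Since
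$|\mE(z)|\le\exp(|\gamma_1z|+\delta|z|^2/2)$, bounds on $\gamma_1$ and
$\delta$ confine $\mE$ to a compact subset of the Laguerre--P\'olya class,
whatever its degree. Put $\Sigma_\le=\langle v_\le,Rv_\le\rangle$. Given
$H^{(x)}$, this has the law of $\sum_j\alpha_j\xi_j^2$ with independent
standard Gaussians $\xi_j$. Consequently,
\begin{equation}\label{eq:law}
 \E\big[\me^{\mi\theta\Sigma_\le}\mid H^{(x)}\big]=\mE(2\mi\theta)^{-1/2},
 \qquad
 \E\big[\Sigma_\le^2\mid H^{(x)}\big]=\gamma_1^2+2\delta.
\end{equation}
Formulas of this kind are familiar from ergodic measures on infinite matrices
\cite{OV}.

\subsection{Bounds for the parameters}
A bound on the intensity of a configuration controls its reciprocal-square sum
uniformly. It controls the reciprocal sum only with a logarithmic loss.
\begin{lemma}\label{lem:reciprocal}
Let $(x_j)$ be a random configuration of at most $k\ge1$ real points, with
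intensity at most $w$ times Lebesgue measure. For an absolute constant $C$,
\[
 \E\Big(\sum_jx_j^{-2}\Big)^{1/4}\le C\sqrt w,\qquad
 \E\Big(\sum_j|x_j|^{-1}\Big)^{1/2}\le C\sqrt w\,(1+\log k).
\]
\end{lemma}
\begin{proof}
By scaling, take $w=1$. For $y\ge1$, the interval $[-1/y,1/y]$ contains a
point with probability at most $2/y$. The points outside it contribute at most
$2y$ to the expectation of the first sum. They contribute at most
$2\log(ky)+1$ to that of the second, because the points with $|x_j|>k$
contribute at most one. Markov's inequality gives
\[
 \PP\Big(\sum_jx_j^{-2}>y^2\Big)\le\frac4y,\qquad
 \PP\Big(\sum_j|x_j|^{-1}>y\Big)\le\frac{3+2\log(ky)}y.
\]
Integrate against $y^{-1/2}\dd y$.
\end{proof}

The decay of the couplings absorbs the logarithm if the lemma is applied one
level at a time. We need the result in conditional form.
\begin{proposition}\label{prop:tight}
Let $B=B_m(x)$. Uniformly in $u$, $m$ and the model matrix, almost surely,
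\[
 \E\big[|\gamma_1|^{1/2}+\delta^{1/4}+|\Sigma_\le|^{1/2}\bigm|H^{(B)}\big]\le C.
\]
\end{proposition}
\begin{proof}
Let $Y\subset B\setminus\{x\}$. By Schur's formula, the compression of $R$ to
$Y$ is $(V+A')^{-1}$. Here $V$ is the diagonal part of $H$ on $Y$, and it is
independent of the pair formed by $H^{(B)}$ and the symmetric matrix $A'$.

First let $Y$ be the support of $D$. The zeros of $\mE$ are the eigenvalues of
$A^{-1}=D^{-1/2}(V+A')D^{-1/2}$. The entry $V_y/D_{yy}$ has density at most
$\|p\|_\infty D_{yy}$. By Lemma~\ref{lem:wegner}(i), the zeros have
conditional intensity at most $\|p\|_\infty T$. Lemma~\ref{lem:reciprocal}
now bounds $\delta^{1/4}$.

Next take $Y=B_r(x)\setminus\{x\}$ with $r\le m$. Then $\tr P_rR$ is the
reciprocal sum of fewer than $N_r$ points, of conditional intensity at most
$\|p\|_\infty N_r$. Since $\gamma_1=\sum_{r=1}^m(t_r/N_r)\tr P_rR$,
\[
 \E\big[|\gamma_1|^{1/2}\bigm|H^{(B)}\big]
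 \le C\sum_{r\ge1}\sqrt{t_r}\,(1+r)\le C.
\]
The bound for $\Sigma_\le$ follows from \eqref{eq:law} and Jensen's
inequality.
\end{proof}

\subsection{Proof of the main bound}
The upper bound in Lemma~\ref{lem:wegner}(ii) uses that a single site hardly
affects $\cN(I)$. With Proposition~\ref{prop:tight}, the same principle works
in the opposite direction. For lower bounds on the mean density of the lattice
Anderson model, see \cite{Wegner,HM}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By Proposition~\ref{prop:tight}, there is a constant $L$ such that
\begin{equation}\label{eq:half}
 \PP\big(|\Sigma_\le|\le L\bigm|H^{(B)}\big)\ge1/2.
\end{equation}
By \eqref{eq:averaging} and site symmetry, the mean density of states is
$\E\,p(u+\Sigma(u))$. Taking $m=n$ in \eqref{eq:half} proves (i).

For (ii) we may assume that $n$ is large. Choose $m\le C\log n$ with
$\sum_{r>m}t_r\le n^{-3}$, and put $k_0=N_m\le n^C$. For real $k$ let
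$q(k)=\PP(\cN(I)\le k)$. Fix $k\ge0$ and a site $x$, and define
$F=\{\cN^{(B)}(I)\le k-k_0\}$ with $B=B_m(x)$. By interlacing,
\[
 \{\cN(I)\le k-2k_0\}\subset F\subset\{\cN(I)\le k\}.
\]

We first show that the levels above $m$ are negligible on $F$. For $y\ne x$,
\[
 F\subset\{\cN^{(x,y)}(I)\le k\}\subset\{\cN(I)\le k+2\}.
\]
The middle event does not depend on $H_{yy}$. Averaging over this entry, the
spectral measures of $H^{(x)}$ satisfy
\[
 \E\big[\ind_F\,\mu_y^{(x)}(J)\big]\le C|J|\,q(k+2)
\]
for all Borel sets $J$. Fix $u\in I$ and put $R_*=|R|\,\ind_{|R|\le N^2}$.
Summing the last bound over $y$, or integrating it in the spectral variable,
gives
\[
 \PP(F,\ \|R\|>N^2)\le CN^{-1}q(k+2),\qquad
 \E\big[\ind_F(R_*)_{yy}\big]\le Cn\,q(k+2).
\]
When $\|R\|\le N^2$, the Cauchy--Schwarz inequality gives
\[
 |\Sigma-\Sigma_\le|\le n^{-3/2}\langle v_\le,R_*v_\le\rangle
 +(1+n^{3/2})\langle v_>,R_*v_>\rangle.
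\]
Both $F$ and $R_*$ are determined by $H^{(x)}$. The covariances of $v_\le$ and
$v_>$ are diagonal, with traces at most $T$ and $n^{-3}$. Markov's inequality
therefore yields
\begin{equation}\label{eq:highlevels}
 \PP\big(F,\ |\Sigma-\Sigma_\le|>1\big)\le Cn^{-1/2}q(k+2).
\end{equation}

Let $c_1>0$ be a uniform lower bound for $p$ on $W+[-L-1,L+1]$. Combining
\eqref{eq:averaging}, \eqref{eq:half} and \eqref{eq:highlevels},
\[
 \E\big[\ind_{\cN(I)\le k}\,\mu_x(I)\big]\ge\E\big[\ind_F\,\mu_x(I)\big]
 \ge c_1|I|\Big(\frac12q(k-2k_0)-Cn^{-1/2}q(k+2)\Big).
\]
The sum over $x$ of the left side is
$\E[\cN(I)\ind_{\cN(I)\le k}]\le k\,q(k+2)$. For large $n$ we obtain
\[
 q(k-2k_0)\le\frac12\,q(k+2),\qquad 0\le k\le c_1N|I|/8.
\]
Starting from $q(c_1N|I|/16)$, this can be applied
$\lfloor c_1N|I|/(32(k_0+1))\rfloor$ times. This proves (ii).
\end{proof}

\section{The spectral type}\label{sec:type}
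By site symmetry, it suffices to determine the type of the spectral measure
$\mu=\mu_1$ of the infinite operator $H$. Integrals without an indicated
variable are over $u\in\R$.

\subsection{Convex functionals of the resolvent}
Let $\Lambda$ be the half-Laplacian,
\[
 \Lambda f(u)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{f(u)-f(y)}{(u-y)^2}\,\dd y.
\]
Since $h$ and $b$ are Poisson integrals, $h_\eta=-\Lambda h$ and
$a_u=b_\eta=-\Lambda b$. For convex $\Theta$, the tangent-line inequality
gives the pointwise bound of C\'ordoba and C\'ordoba \cite{CC},
\begin{equation}\label{eq:CC}
 \Theta'(f)\Lambda f\ge\Lambda\big(\Theta(f)\big).
\end{equation}

The next identity is used for both halves of the dichotomy. It separates the
effect of the transport from that of the noise.
\begin{lemma}\label{lem:ito}
Let $\eta=\eta_s\in(0,2]$ decrease at constant speed $\kappa$, and evaluate
$a,b,h$ for $H(s)$ at $u+\mi\eta_s$. Consider the two cases
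\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $0\le\phi\in C_c^\infty(\R)$, $\Theta(h)=h^2/(A+h)$ with $A>0$, and $q=1$;
\item $\phi=1$, $\Theta(h)=-h^{3/4}$, and $q=3/4$.
\end{enumerate}
Then $\Gamma=\Theta'(h)\Lambda h-\Lambda(\Theta(h))$ satisfies
$0\le\Gamma\le Ch^q/\eta$ with an absolute constant $C$. The function
$s\mapsto\E\int\phi\,\Theta(h)$ is continuous, and within each stage
\begin{equation}\label{eq:ito}
 \frac{\dd}{\dd s}\E\int\phi\,\Theta(h)
 =\E\int\phi\Big[(\kappa-b)\Gamma
 +\frac{\Theta''(h)}{2N}\Big(\frac{h^2}{\eta^2}-h_\eta^2\Big)\Big]
 +\E\int r\,\Theta(h).
\end{equation}
Here $|r|\le C(\phi,\kappa)$ in case \textnormal{(a)}, and $r=0$ in case
\textnormal{(b)}.
\end{lemma}
\begin{proof}
Put $F=\Theta(h)$. In both cases $\Theta$ is convex and
$|\Theta|+h|\Theta'|+h^2\Theta''\le Ch^q$. Thus $\Gamma\ge0$, and
\eqref{eq:derivatives} gives $|\Theta'(h)\Lambda h|\le Ch^q/\eta$ and
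$|F_{uu}|\le Ch^q/\eta^2$. We have $h(y)\le3h(u)$ for $|y-u|\le\eta$, so this
range contributes at most $Ch^q/\eta$ to $-\Lambda F(u)$. In case (b), the
remaining range contributes at most $Ch^q/\eta$ because $F\le0$. In case (a)
it contributes at most
\[
 \frac1\pi\int_{|y-u|>\eta}\frac{h(y+\mi\eta)}{(y-u)^2}\,\dd y
 \le\frac2\eta\,h(u+2\mi\eta)\le\frac{4h}\eta.
\]
This proves the bound on $\Gamma$.

By \eqref{eq:flow}, the drift of $h$ is
$ah_u-(b-\kappa)\Lambda h+h_{uu}/(2N)$. By \eqref{eq:brackets}, the drift of
$F$ is then
\[
 aF_u-(b-\kappa)\Lambda F+\frac{F_{uu}}{2N}
 +(\kappa-b)\Gamma+\frac{\Theta''(h)}{2N}\Big(\frac{h^2}{\eta^2}-h_\eta^2\Big).
\]
On compact time intervals, every term and the diffusion coefficient are
bounded by a constant times $h^q$. Using \eqref{eq:threequarters} in case (b),
we may take expectations and integrate against $\phi$. Move the operators in
the first three terms off $F$. They produce $\int rF$ with
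\[
 r=-\phi'a+\phi\Lambda b-\Lambda(\phi b)+\kappa\Lambda\phi+\frac{\phi''}{2N}.
\]
This vanishes when $\phi=1$. Since
$a(u)=\pi^{-1}\mathrm{p.v.}\int b(y)(y-u)^{-1}\dd y$, the first three terms of
$r$ add up to
\[
 \frac1\pi\int\frac{\phi(y)-\phi(u)-\phi'(u)(y-u)}{(y-u)^2}\,b(y)\,\dd y.
\]
As $\int b=\pi$, this is at most $\|\phi''\|_\infty/2$ in absolute value.
\end{proof}

\subsection{Absolutely continuous spectrum}
Assume $\sum\tau_r^{-1}<\infty$ and fix $0\le\phi\in C_c^\infty(\R)$. By
Theorem~\ref{thm:lower}(i), there is $\kappa>0$ such that every model matrix
satisfies
\begin{equation}\label{eq:kappa}
 \E\,b(u+\mi\eta)\ge8\kappa,\qquad u\in\operatorname{supp}\phi,\quad0<\eta\le1.
\end{equation}
Put $\eta_s=\kappa(T-s)$. The transport term in \eqref{eq:ito} is positive
only where $b<\kappa$. We show that this happens with summable probability.
Theorem~\ref{thm:lower}(ii) does not suffice for this when $\tau_n$ grows
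slowly.

\begin{lemma}\label{lem:holes}
With $b$ evaluated at $u+\mi\eta_s$,
\[
 \sum_n\ \sup_{s\in[T_{n-1},T_n)}\int\phi\,\PP(b<\kappa)<\infty.
\]
\end{lemma}
\begin{proof}
Choose a convex nonincreasing $C^2$ function $\chi$ on $[0,\infty)$ which is
affine on $[0,\kappa]$, equals one at $\kappa$, and vanishes on
$[2\kappa,\infty)$. Put $y(s)=\E\int\phi\,\chi(b)$, and let $y_n$ be its
supremum over stage $n$. It suffices to prove $\sum y_n<\infty$.

Let $\Psi(b)=(b-\kappa)\chi'(b)-\chi(b)$. Then
$\Psi'(b)=(b-\kappa)\chi''(b)\ge0$. Hence the primitive $\Xi$ of $\Psi$ that
vanishes on $[2\kappa,\infty)$ is convex and bounded. The drift of $b$ is
$ab_u-(b-\kappa)\Lambda b+b_{uu}/(2N)$. Integration by parts and
\eqref{eq:CC} give
\begin{align*}
 \int\phi\,\chi'(b)\big(ab_u-(b-\kappa)\Lambda b\big)
 &=-\int\phi'a\,\chi(b)-\int\phi\,\Psi(b)\Lambda b\\
 &\le C\int|\phi'a|-\int\Xi(b)\Lambda\phi.
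\end{align*}
The last integral is bounded, since $\Lambda\phi\in L^1$.
Lemma~\ref{lem:wegner}(i) gives $\E|a|\le C\log(2+1/\eta)\le Cn$. Next,
$\chi'(b)b_{uu}\le\partial_u^2\chi(b)$, whose integral against $\phi$ is
bounded. By \eqref{eq:brackets}, the It\^o correction is at most
$C/(N^2\eta^3)$. In view of \eqref{eq:remaining}, $y$ increases by at most
$C(nt_n+\tau_n^{-2})$ during stage $n$.

At the start of a stage, $b=(b'+b'')/2$ with $b',b''$ independent and
identically distributed. If either is at least $4\kappa$, then $\chi(b)=0$.
By convexity,
\[
 \E\chi(b)\le\tfrac12\,\E\big[\chi(b')\ind_{b''<4\kappa}
 +\chi(b'')\ind_{b'<4\kappa}\big]=\PP(b'<4\kappa)\,\E\chi(b').
\]
Since $\tau_n\to\infty$, we have $N\eta\ge1$ at all late times, and
\eqref{eq:upper} gives $\E(b')^2\le C$. By \eqref{eq:kappa} and the
Paley--Zygmund inequality, $\PP(b'<4\kappa)\le1-c$ on the support of $\phi$.
Thus, for large $n$,
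\[
 y_n\le(1-c)\,y_{n-1}+C(nt_n+\tau_n^{-2}).
\]
The last term is summable, and therefore so is $y_n$.
\end{proof}

It remains to add up the contributions of the noise.
\begin{proposition}\label{prop:ac}
If $\sum\tau_r^{-1}<\infty$, then almost surely $H$ has purely absolutely
continuous spectrum, equal to $\R$.
\end{proposition}
\begin{proof}
Use case (a) of Lemma~\ref{lem:ito}. Site symmetry gives
$\E[h\ind_{b<\kappa}]=\E[b\ind_{b<\kappa}]\le\kappa\PP(b<\kappa)$. Since
$\int h=\pi$,
\[
 \frac{\dd}{\dd s}\E\int\phi\,\Theta(h)
 \le\frac C\eta\int\phi\,\PP(b<\kappa)+\frac C{N\eta^2}+C,
\]
with $C$ independent of $A$. Over stage $n$, the integral of $1/\eta$ is
bounded and that of $1/(N\eta^2)$ is at most $C/\tau_n$. By
Lemma~\ref{lem:holes}, the right side is integrable up to time $T$. Let
$\epsilon(s_0)$ be its integral over $[s_0,T)$. As
$\Theta(h)\le h/(A\eta)$,
\begin{equation}\label{eq:ui}
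 \E\int\phi\,\Theta(h)\Big|_s
 \le\frac{\pi\|\phi\|_\infty}{A\eta_{s_0}}+\epsilon(s_0),\qquad s_0\le s<T.
\end{equation}

Along $s=T_n$, the measures $h\,\dd u$ converge weakly to $\pi\mu$ almost
surely, by Lemma~\ref{lem:sa}. The function $h-\Theta(h)=Ah/(A+h)$ lies
between $0$ and $\min(A,h)$. Every vague limit point of
$(h-\Theta(h))\,\dd u$ is therefore absolutely continuous and dominated by
$\pi\mu$, hence by $\pi\mu^{\mathrm{ac}}$. It follows that
\[
 \liminf_{n\to\infty}\int\phi\,\Theta(h)\Big|_{T_n}
 \ge\pi\int\phi\,\dd\mu^{\mathrm{sing}}.
\]
Apply Fatou's lemma in \eqref{eq:ui}, let $A\to\infty$, and then let
$s_0\uparrow T$. Since $\phi$ was arbitrary, $\mu^{\mathrm{sing}}=0$ almost
surely.

In particular, the spectrum equals the essential spectrum. For an open
interval $I$, the event that $I$ meets the essential spectrum is unaffected by
changing finitely many entries. It has positive probability, because
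$\E\mu(I)>0$ by Theorem~\ref{thm:lower}(i). Kolmogorov's zero--one law
completes the proof.
\end{proof}

\subsection{Singular spectrum}
We now let the line descend faster than the typical value of $b$. The
transport then reinforces the noise.
\begin{proposition}\label{prop:singular}
If $\sum\tau_r^{-1}=\infty$, then $\mu$ is almost surely singular.
\end{proposition}
\begin{proof}
Let $K$ be large, $0<\eta_*\le1$, and $\eta_s=2K(T-s)+\eta_*$. Start at a time
$s_0$ with $2K(T-s_0)\le1$. By \eqref{eq:remaining} and $\inf\tau_r>0$, we
have $N\eta_s\ge1$ if $K$ is large enough. Constants in this proof do not
depend on $K$ or $\eta_*$.

Use case (b) of Lemma~\ref{lem:ito} with $\kappa=2K$. At a fixed time put
$J(\eta)=\int h(u+\mi\eta)^{3/4}\,\dd u$. Since $\int\Lambda(\Theta(h))=0$ and
$h$ is harmonic,
\[
 J'=\int\Gamma\ge0,\qquad -J''=\int\Theta''(h)(h_u^2+h_\eta^2).
\]
Also $\Theta''(h)h^2=\frac3{16}h^{3/4}$ and $b-2K\le-K+(b-K)_+$. Thus
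\eqref{eq:ito} gives
\begin{equation}\label{eq:J}
 \frac{\dd}{\dd s}\E J\le\E\Big[-KJ'-\frac{J''}{2N}-\frac{3J}{32N\eta^2}\Big]
 +\frac C\eta\,\E\int(b-K)_+h^{3/4}.
\end{equation}

By \eqref{eq:derivatives} and the monotonicity of $h/\eta$, we have
$|J'''|\le CJ(\eta)/\eta^3$ on $[\eta,2\eta]$. For $0<\theta\le1$, Taylor
expansion of the inequality $J'(\eta+\theta\eta)\ge0$ yields
\[
 -J''\le\frac{J'}{\theta\eta}+\frac{C\theta J}{\eta^2}.
\]
Fix $\theta$ with $C\theta\le1/16$, and take $K\ge1/\theta$. The square
bracket in \eqref{eq:J} is then at most $-J/(16N\eta^2)$.

By site symmetry and Jensen's inequality, replacing $h$ by $b$ can only
increase the last term of \eqref{eq:J}. H\"older's inequality,
\eqref{eq:upper} and \eqref{eq:threequarters} give
\[
 \E\int b^2\ind_{b>K}\le\int(\E b)^{3/4}\big(\E[b^5\ind_{b>K}]\big)^{1/4}
 \le CK^{5/4}\me^{-(K-C_0)N\eta/4}.
\]
Since $N\eta\ge1$, there are numbers $\epsilon_K$, tending to zero as
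$K\to\infty$, such that
\[
 \frac{\dd}{\dd s}\E J\le-\frac{\E J-\epsilon_K}{16N\eta^2}.
\]
Integrate from $s_0$ to $T_n$ and let $n\to\infty$. By Lemma~\ref{lem:sa} and
Fatou's lemma, the resolvent of $H$ satisfies
\[
 \E\int\big(\im G_{11}(u+\mi\eta_*)\big)^{3/4}
 \le\epsilon_K+C\exp\Big(-\int_{s_0}^T\frac{\dd s}{16N\eta_s^2}\Big).
\]
For $\eta_*=0$, stage $n$ contributes at least $c/(K^2\tau_n)$ to the last
integral. The integral therefore diverges as $\eta_*\downarrow0$. Apply
Fatou's lemma again and let $K\to\infty$. Almost surely
$\im G_{11}(u+\mi0)=0$ for almost every $u$, so $\mu$ is singular.
\end{proof}

\subsection{Absence of eigenvalues}
Finally we exclude atoms. The argument follows the criterion of Simon and
Wolff \cite{SW}, combined with a zero--one law in the spirit of \cite{AW}.
\begin{proposition}\label{prop:noatoms}
Under \eqref{eq:R}, $\mu$ almost surely has no atoms.
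\end{proposition}
\begin{proof}
Here $G$ is the resolvent of $H$. Fix $u\in\R$, and for integers $K\ge1$ put
\[
 Y_{r,K}=\frac1{N_r}\sum_{y\in B_r}\im G_{yy}(u+\mi K/N_r),\qquad
 Z=\limsup_{K\to\infty}\limsup_{r\to\infty}Y_{r,K}.
\]
Theorem~\ref{thm:lower}(i) and Lemma~\ref{lem:wegner}(iii) pass to infinite
volume by Lemma~\ref{lem:sa}. The first gives $c(u)\le\E Y_{r,K}\le C$ when
$K\le N_r$. The second, together with
$\sum_y(\im G_{xy})^2\le\im G_{xx}/\eta$, gives $\E Y_{r,K}^2\le C$. By the
Paley--Zygmund inequality and the reverse Fatou lemma, $\PP(Z>0)>0$.

A perturbation of rank $k$ changes $Y_{r,K}$ by at most $2k/K$, so it does not
change $Z$. By the zero--one law, $Z>0$ almost surely. For the same reason,
$Z$ is unchanged when site $1$ is deleted. Write $R(z)=(H^{(1)}-z)^{-1}$, and
let $Y^{(1)}_{r,K}$ be the corresponding variables. The off-diagonal part $v$
of the first column has covariance $D=\sum_{r\ge1}(t_r/N_r)P_r$. As
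$\eta\downarrow0$, the quantity $M_\eta=\tr(D|R(u+\mi\eta)|^2)$ increases, and
for every $K$,
\[
 \lim_{\eta\downarrow0}M_\eta
 \ge\sum_r\frac{t_r}{N_r}\tr\big(P_r|R(u+\mi K/N_r)|^2\big)
 =\frac1K\sum_r\tau_rY^{(1)}_{r,K}.
\]
Since $Z>0$ and $\inf\tau_r>0$, the limit is almost surely infinite. Given
$H^{(1)}$, the variable $Q_\eta(u)=\|R(u+\mi\eta)v\|^2$ is a positive Gaussian
quadratic form of mean $M_\eta$. Hence
$\E[\me^{-Q_\eta(u)}\mid H^{(1)}]\le(1+2M_\eta)^{-1/2}$, and
$Q_\eta(u)\uparrow\infty$ almost surely.

By Fubini's theorem, $\mathcal A=\{u:\sup_\eta Q_\eta(u)<\infty\}$ is almost
surely Lebesgue null. This set does not depend on $H_{11}$, so spectral
averaging gives $\mu(\mathcal A)=0$ almost surely. On the other hand, Schur's
formula gives $\im G_{11}=\eta(1+Q_\eta(u))|G_{11}|^2$. At an atom of mass
$m>0$ we have $|G_{11}|\ge m/\eta$ and $\im G_{11}\le1/\eta$, whence
$Q_\eta(u)\le m^{-2}$. All atoms thus lie in $\mathcal A$, and there are none.
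\end{proof}

\section{The local law and the sine limit}\label{sec:finite}
Assume \eqref{eq:P}. Fix a compact interval $W$ and $0<\alpha<\sigma$, and put
\[
 \eta_l=N_l^{-1+\alpha},\qquad e_l=N_l^{-\alpha/2}.
\]
For a block $B$ of level $l$, let $H_B$ be the copy of $H_l$ carried by $B$,
and let $S_B$ be the normalised trace of its resolvent. If $B',B''$ are the
halves of $B$, then $H_B$ arises from $H_{B'}\oplus H_{B''}$ by a flow of
duration $t_l$.

\subsection{Characteristics}
We use the method of random characteristics, as in \cite{HL,vSW3,vSW2}. A
\emph{characteristic} solves $\dot z_s=-S_s(z_s)$, where $S_s$ is the
normalised trace at time $s$. It can always be continued backwards in time,
and its initial point is a holomorphic function of its final point. Along it,
$b\,\dd s=-\dd\eta$. By $b\le1/\eta$, \eqref{eq:derivatives} and the
Cauchy--Schwarz inequality, a characteristic of duration $t$ from $\omega$ to
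$z$ satisfies
\begin{equation}\label{eq:displacement}
 (\im\omega)^2\le(\im z)^2+2t,\qquad
 |\omega-z|^2\le t\log(\im\omega/\im z).
\end{equation}
Moreover,
\[
 \frac{|S(z)-S(z')|}{|z-z'|}
 \le\frac12\Big(\frac{\im S(z)}{\im z}+\frac{\im S(z')}{\im z'}\Big).
\]
Hence $|z_s-z_s'|(\im z_s\im z_s')^{1/2}$ is nonincreasing for any two
characteristics. A characteristic that starts in a fixed bounded set and stays
above height $1/N$ therefore remains within $CN^{-9}$ of one started from the
grid $N^{-10}(\mathbb Z+\mi\mathbb Z)$. Resolvents are $O(N^2)$-Lipschitz at
these heights, so it suffices to estimate polynomially many adapted
characteristics. We call this the \emph{grid argument}. All these remarks
remain valid across several stages.

The next lemma collects what we need from a single block.
\begin{lemma}\label{lem:good}
There are $\kappa,K>0$ such that the flow of a block $B$ of level $l$ has the
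following properties with overwhelming probability.
\begin{enumerate}
\item At all times, every interval $I\subset W+[-4,4]$ with $|I|\ge\eta_l$
contains at least $\kappa N_l|I|$ eigenvalues. Moreover,
$\kappa\le\im S_s(z)\le K$ whenever $\dist(\re z,W)\le1$ and
$\eta_l\le\im z\le1$.
\item If $\dist(\re z,W)\le2$ and $\eta_l/2\le\im z\le2$, the characteristic
ending at $z$ satisfies $\sup_s|S_s(z_s)-S_B(z)|\le e_l$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), apply Theorem~\ref{thm:lower}(ii) and \eqref{eq:upper} on a grid of
times, intervals and spectral parameters of mesh $N_l^{-10}$. With
overwhelming probability the matrix moves by at most $N_l^{-3}$ in norm
between grid times. The bounds extend off the grid after adjusting the
constants. The lower bound on $\im S_s$ follows from the count in
$[u-\eta,u+\eta]$.

For (ii), stop each grid characteristic at height $\eta_l/4$. By
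\eqref{eq:derivatives}--\eqref{eq:brackets}, the drift of $S_s(z_s)$ is at
most $b/(N_l\eta^2)$ in absolute value, and its bracket grows at rate at most
$2b/(N_l^2\eta^3)$. Since $b\,\dd s=-\dd\eta$, the total drift is
$O(N_l^{-\alpha})$ and the total bracket is $O(N_l^{-2\alpha})$. The
exponential martingale inequality and the grid argument prove (ii).
\end{proof}

We call such a block \emph{good}. For fixed $\theta>0$, with overwhelming
probability in $N_n$, all blocks in $B_n$ of level at least $\theta n$ are
good.

\subsection{Eigenvectors}
The lower bound on $\im S$ lifts a backward characteristic quickly away from
the real axis. The noise that it accumulates is therefore bounded. This is the
mechanism of \cite[Section~5]{vSW2}.
\begin{proposition}\label{prop:vectors}
Theorem \textnormal{B(ii)} holds.
\end{proposition}
\begin{proof}
Put $m=\lceil\alpha n\rceil$, and suppose that $B_{m+1},\dots,B_n$ are good.
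Follow the characteristic of $H(s)$ backwards from $u+\mi\eta_n$, $u\in W$,
from time $T_n$ to time $T_m$. For large $n$, \eqref{eq:displacement} keeps it
within distance one of $u$. By Lemma~\ref{lem:good}(i) and backward induction
on $l$, its height in stage $l$ is at least $\eta_l$ and changes at speed at
least $\kappa$. The induction uses $\kappa t_{l+1}\ge\eta_l$. Writing $N(s)$
for the current size, we obtain
\begin{equation}\label{eq:clock}
 \int_{T_m}^{T_n}\frac{\dd s}{N(s)(\im z_s)^2}
 \le\sum_{l>m}\frac1{\kappa N_l\eta_l}\le1.
\end{equation}
At time $T_m$ the trivial bound gives
$h\le1/(\kappa t_{m+1})\le CN_n^\alpha$.

Along an adapted characteristic, \eqref{eq:derivatives}--\eqref{eq:brackets}
show that the drift of $\log h$ and the rate of its bracket are at most
$C/(N(s)(\im z_s)^2)$. Stop each grid characteristic when its height reaches
$1/N_n$ or the integral in \eqref{eq:clock} reaches two. The probability that
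$\log h$ increases by more than $\alpha\log N_n$ is at most
$C\me^{-cn^2}$. By the grid argument, with overwhelming probability,
$h(u+\mi\eta_n)\le N_n^{3\alpha}$ at time $T_n$ for all $u\in W$.

An eigenvector with eigenvalue $u$ satisfies
$|\psi(1)|^2\le\eta_nh(u+\mi\eta_n)$. Site symmetry and a union bound give
$\|\psi\|_\infty^2\le N_n^{-1+4\alpha}$. Finally, replace $\alpha$ by
$\alpha/2$.
\end{proof}

\subsection{The local law}
Define the rectangles
\[
 \cD_l=\Big\{z:\ \dist(\re z,W)\le\sum_{r>l}t_r^{1/4},\quad
 \eta_l\le\im z\le K(T-T_l)\Big\}.
\]
We first show that $S_B$ varies slowly on $\cD_l$ in the hyperbolic metric.
Its hyperbolic derivative is
\[
 d_B(z)=\frac{\im z\,|S_B'(z)|}{\im S_B(z)}\in[0,1].
\]
\begin{lemma}\label{lem:contraction}
Suppose that $n$ is large and all blocks in $B_n$ of level at least $n/4$ are
good. Then $d_B\le N_n^{-c}$ on $\cD_l$ for every block $B\subset B_n$ of
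level $l\ge n/2$.
\end{lemma}
\begin{proof}
Let $B$ be a good block of level $l\ge n/4$ and let $z=u+\mi\eta\in\cD_l$.
The number $d_B(z)$ is the modulus of the average of the unit complex numbers
$|\lambda_j-z|^2/(\lambda_j-z)^2$, with weights proportional to
$|\lambda_j-z|^{-2}$. By Lemma~\ref{lem:good}(i), each of
$[u-\eta/2,u+\eta/2]$ and $[u+2\eta,u+3\eta]$ carries a fixed positive
fraction of the weight. The real parts of these numbers are at most $-3/5$ on
the first interval and at least $3/5$ on the second. Hence
\begin{equation}\label{eq:strict}
 d_B(z)\le1-c.
\end{equation}

Put $\overline S=(S_{B'}+S_{B''})/2$, and let $\omega(z)$ be the initial point
of the characteristic ending at $z$. Lemma~\ref{lem:good}(i) gives
$\kappa t_l\le\im\omega-\eta\le Kt_l$. Together with
\eqref{eq:displacement}, this shows that $\omega\in\cD_{l-1}$. On the disc of
radius $\eta/2$ about $z$, Lemma~\ref{lem:good}(ii) gives
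\begin{equation}\label{eq:subordination}
 |S_B(\zeta)-\overline S(\omega(\zeta))|\le e_l,\qquad
 |\omega(\zeta)-\zeta-t_lS_B(\zeta)|\le t_le_l.
\end{equation}
We have $t_l|\overline S'(\omega)|\le K/\kappa$ by \eqref{eq:derivatives}.
Cauchy's estimate, applied to both inequalities, therefore yields
\[
 |S_B'(z)|\le|\overline S'(\omega)|\big(1+t_l|S_B'(z)|\big)+Ce_l/\eta.
\]
Put $y=t_l\im S_B(z)/\eta$, so that $y\ge c$ on $\cD_l$. By
\eqref{eq:subordination}, $\im\omega=\eta(1+y)(1+O(e_l))$ and
$\im\overline S(\omega)=(1+O(e_l))\im S_B(z)$. The hyperbolic derivative of
$\overline S$ is at most $\max(d_{B'},d_{B''})$. Multiplying the last display
by $\eta/\im S_B(z)$ gives
\[
 d_B(z)\le\frac{1+y\,d_B(z)}{1+y}
 \max\big(d_{B'}(\omega),d_{B''}(\omega)\big)+Ce_l.
\]
By \eqref{eq:strict}, the fraction is bounded by a constant smaller than one.
Iterate down to level $\lceil n/4\rceil$, where $d\le1$.
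\end{proof}

The random displacement of the characteristic can now be ignored. What remains
is a law of large numbers.
\begin{proposition}\label{prop:locallaw}
The measure $\E\mu_1$ has a continuous positive density $\rho$. With
overwhelming probability,
\[
 |\im S_n(z)-\pi\rho(\re z)|\le N_n^{-c}
 \qquad\text{for all }z\in\cD_n\text{ with }\re z\in W.
\]
\end{proposition}
\begin{proof}
Work on the event of Lemma~\ref{lem:contraction}. Put $m=\lceil n/2\rceil$,
let $B$ have level $l>m$, and let $u\in W$. Integrating
$|S_B'|\le K/\eta$ from height one gives $|S_B(u+\mi\eta_l)|\le Cn$. Thus
$\omega(u+\mi\eta_l)$ has height at least $\kappa t_l$ and real part within
$Cnt_l$ of $u$. A horizontal and a vertical segment in $\cD_{l-1}$, of total
hyperbolic length $O(n)$, join it to $u+\mi\eta_{l-1}$. By
Lemma~\ref{lem:contraction} and \eqref{eq:subordination},
\begin{equation}\label{eq:onestep}
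 \Big|S_B(u+\mi\eta_l)-\frac12(S_{B'}+S_{B''})(u+\mi\eta_{l-1})\Big|
 \le N_n^{-c}.
\end{equation}

Put $f_n(u)=\E\im S_n(u+\mi\eta_n)$. Take expectations in
\eqref{eq:onestep} with $l=n$, using the bound $N_n$ on the exceptional event.
We get $|f_n-f_{n-1}|\le CN_n^{-c}$ on $W$. Hence the continuous functions
$f_n$ converge uniformly on $W$, at rate $O(N_n^{-c})$. By
Lemma~\ref{lem:sa}, $f_n\,\dd u$ converges weakly to $\pi\E\mu_1$. As $W$ is
arbitrary, $\E\mu_1$ has a continuous density $\rho=\pi^{-1}\lim f_n$. It is
positive by Theorem~\ref{thm:lower}(i).

Iterating \eqref{eq:onestep} shows that $\im S_n(u+\mi\eta_n)$ is within
$nN_n^{-c}$ of the average of $\im S_B(u+\mi\eta_m)$ over the $2^{n-m}$ blocks
of level $m$. These variables are independent, and on our event they are at
most $K$. Their truncations at $K$ have mean $f_m(u)+O(N_n^{-1})$. Hoeffding's
inequality places the average within $N_n^{-1/5}$ of $f_m(u)$, with
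overwhelming probability. A grid makes this uniform in $u\in W$. Finally,
Lemma~\ref{lem:contraction} extends the estimate vertically through $\cD_n$,
after decreasing $c$.
\end{proof}

\subsection{The sine limit}
We recall \cite[Definition~2.1 and Theorem~2.2]{LSY}. Let $V$ be a
deterministic real symmetric $N\times N$ matrix with $\|V\|\le N^C$ and
normalised resolvent trace $S_V$. Suppose that, for some $\theta>0$, the
scales $g,\ell,t$ satisfy
\[
 N^{-1+\theta}\le g,\qquad N^\theta g\le t\le N^{-\theta}\ell^2,\qquad
 \ell\le N^{-\theta},
\]
and that $c\le\im S_V(u+\mi\eta)\le C$ for $|u-E|\le\ell$ and $g\le\eta\le10$.
Let $m_t$ be the Stieltjes transform solving $m_t(z)=S_V(z+tm_t(z))$, and put
$\rho_{\mathrm{fc}}=\pi^{-1}\im m_t(E+\mi0)$. Let $\lambda_j$ be the
eigenvalues of $V+\sqrt t\,\Phi$, with $\Phi$ a GOE matrix normalised as
above. Then, as $N\to\infty$, every correlation function of the points
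$N\rho_{\mathrm{fc}}(\lambda_j-E)$ converges to that of $\Sine_1$, when tested
against smooth compactly supported functions. Since $\Sine_1$ is determined by
its correlation functions, the points converge in distribution.

In our application $V$ is random, and so is $\rho_{\mathrm{fc}}$. The local
law identifies its deterministic limit.
\begin{proposition}\label{prop:sine}
Theorem \textnormal{B(iii)} holds.
\end{proposition}
\begin{proof}
Take $W=[E-1,E+1]$ and $\alpha=\sigma/2$. Condition on
$V=H_{n-1}\oplus H_{n-1}'$, and put $t=t_n$, $g=\eta_{n-1}$ and
$\ell=N^{-\sigma/4}$. By \eqref{eq:P}, the scale conditions hold with
$\theta=\sigma/4$ for large $n$. With probability tending to one, $\|V\|\le N$
and both halves of $V$ satisfy Lemma~\ref{lem:good} and
Proposition~\ref{prop:locallaw}. The required bounds on $\im S_V$ then hold.
For $1\le\eta\le10$ they follow from the case $\eta=1$, since $\eta\im S_V$
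increases with $\eta$.

The function $m_t$ is continuous up to the real axis and satisfies
$|m_t|\le t^{-1/2}$ \cite{Biane}. Put $\zeta(z)=z+tm_t(z)$, so that
$|\zeta(z)-z|\le\sqrt t$. For $\im z>0$ we have
$\im S_V(\zeta)/\im\zeta<1/t$. The ratio $\im S_V(u+\mi\eta)/\eta$ decreases
in $\eta$, and for $u\in W$ it is at least $1/t$ at $\eta=\kappa t$. Letting
$z\to E$, we conclude that $\zeta=\zeta(E)$ satisfies
\[
 \kappa t\le\im\zeta=t\im S_V(\zeta)\le Kt.
\]
Thus $\zeta\in\cD_{n-1}$. Proposition~\ref{prop:locallaw} and continuity of
$\rho$ give
\[
 \rho_{\mathrm{fc}}=\pi^{-1}\im S_V(\zeta)=\rho(\re\zeta)+o(1)=\rho(E)+o(1).
\]
The conditional laws of the points $N\rho(E)(\lambda_j-E)$ therefore converge
to $\Sine_1$ along every sequence of such matrices $V$. Averaging over $V$
completes the proof.
\end{proof}

\end{document}
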